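# Approximate All-Pairs Vertex Min-Cuts in Boolean Matrix Multiplication Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We approximate the $s$-$t$ vertex min-cut values of all pairs, within a polylogarithmic factor, in $n^{\omega+o(1)}$ time in an undirected graph with vertex capacities. The algorithm is a reduction to $n^{o(1)}$ Boolean matrix products. Conversely, a Boolean product reduces to the approximation problem, so the two problems have the same exponent. On graphs with $\tilde O(n)$ edges, the algorithm takes $n^{2+o(1)}$ time, whereas exact values require $n^{3-o(1)}$ time under SETH.

## 1 Introduction

Let $s,t$ be non-adjacent vertices of an undirected graph with vertex capacities. Their *vertex mincut value* $\kappa(s,t)$ is the least total capacity of a set of other vertices that separates them. For edge cuts, the all-pairs problem is well understood. The Gomory-Hu tree [GH61] stores all the answers, and it can now be built in almost-linear time [ALPS23]. Vertex cuts admit no such tree [Ben95, HL07]. The standard solution makes one maxflow call per pair, which takes $n^{4+o(1)}$ time in dense graphs [CKL+22].

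There is evidence that exact answers are expensive. Abboud, Krauthgamer and Trabelsi [AKT20] showed that they require $n^{3-o(1)}$ time under the Strong Exponential Time Hypothesis (SETH), even with $\tilde O(n)$ edges. Huang, Long, Saranurak and Wang [HLSW23] reduced 4-clique detection to the unit-capacity case, known as *all-pairs vertex connectivity*. This gives conditional lower bounds of $n^{4-o(1)}$ for combinatorial algorithms and $n^{\omega(1,2,1)-o(1)}\ge n^{3-o(1)}$ in general. Both reductions detect very small relative changes in a cut value, so they leave the complexity of approximation open. To our knowledge, no $n^{o(1)}$-approximation in truly subcubic time was known, even for unit capacities.

We determine the complexity of polylogarithmic approximation in capacitated graphs: up to $n^{o(1)}$ factors, it is that of Boolean matrix multiplication (BMM). Throughout, graphs are connected, capacities are positive integers bounded by $n^{O(1)}$, and $\tilde O(\cdot)$ hides $\mathrm{polylog}(n)$ factors.

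**Theorem 1.1.** *Given an undirected $n$-vertex graph with vertex capacities, one can compute with high probability values $\tilde\kappa(s,t)$ such that*
$$\kappa(s,t)\le\tilde\kappa(s,t)\le O(\log^5 n)\cdot\kappa(s,t)$$
*for all non-adjacent pairs $s,t$. The algorithm uses $n^{o(1)}$ Boolean products of $n\times n$ matrices and $n^{2+o(1)}$ additional time, and hence $n^{\omega+o(1)}$ time in total.*

*For unit capacities the guarantee also covers adjacent pairs, with $\kappa(s,t)$ defined as the maximum number of internally disjoint $s$-$t$ paths.*

The converse is an easy observation.

**Proposition 1.2.** *For any $1\le\alpha\le n^{O(1)}$, the Boolean product of two $n\times n$ matrices reduces in $O(n^2)$ time to $\alpha$-approximating all vertex mincut values of a capacitated graph on $3n+1$ vertices.*

The products in Theorem 1.1 all have a factor that is about as sparse as the graph. Evaluating them directly gives a second bound, which also allows edge capacities.

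**Theorem 1.3.** *In an undirected $n$-vertex $m$-edge graph with capacities on both vertices and edges, all pairwise mincut values can be $O(\log^5 n)$-approximated with high probability in $mn^{1+o(1)}$ time.*

For $m=\tilde O(n)$ this matches the output size up to $n^{o(1)}$, and is nearly a factor of $n$ below the SETH bound for exact values.

Our starting point is the idea behind the all-pairs edge mincut algorithm of Li, Panigrahi and Saranurak [LPS21]. They partition vertices into *well-linked* sets, which a small cut can only split in an unbalanced way. A cut between two vertices can then be found by separating just one of them from a well-linked set. For vertex cuts, we turn this principle into a formula. We construct at most $n$ clusters $C$, each with a core drawn from a well-linked set, such that
$$\kappa(s,t)\approx\sum_C\min\{\rho_C(s),\rho_C(t)\},$$
where $\rho_C(s)$ is the connectivity from $s$ to the core inside $C$. One maxflow per vertex would still cost $n^3$ time. So we use well-linkedness a second time, to make all flow paths short. The flows of all vertices can then be computed together in few rounds, each consisting of multiplications by one fixed matrix.

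Several ingredients have precedents. Hierarchies of vertex expanders were developed for fault-tolerant connectivity [LS22, LPeS25]. Stars on expanders have been used to shorten flow paths [HJL+25, BBL+25]. Our flow routine is a variant of parallel packing algorithms [LN93, You01], with paths represented implicitly as in [AKR07, HHS23]. Our contribution is the all-pairs formula and its evaluation by Boolean products.

Faster exact algorithms are known in special cases. With unit capacities, the problem takes $m^{2+o(1)}$ time [Tra25], and connectivities up to $k$ take $\tilde O(k^2n^\omega)$ time [AJ23] or $k^3m^{1+o(1)}+\tilde O(n^2)$ time [PSY22]. None of these bounds is below $n^4$ for dense graphs with large connectivities. On the approximation side, Räcke, Schwartz and Stotz [RSS18] studied trees that approximate the vertex cuts between all pairs of sets. Such trees lose a polynomial factor.

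**Organization.** Section 2 states our tools, gives the algorithm, and derives Theorems 1.1 and 1.3. Sections 3 and 4 implement the two main tools. Appendix A contains two short reductions involving Boolean products, including Proposition 1.2.

## 2 All-Pairs Vertex Min-Cuts Algorithm

Fix $G=(V,E)$ with capacities $w:V\to\{1,\dots,W\}$, where $W=n^{O(1)}$. We write $w(S)=\sum_{v\in S}w(v)$, and $N(s)$ for the neighborhood of $s$. Logarithms are base 2. The algorithm estimates the mincuts between all pairs in a given set $Q\subseteq V$, and we put $k=|Q|$.

**Definition 2.1.** A *cut* of a graph $H$ is a partition $(L,S,R)$ of $V(H)$ into possibly empty parts, with no edge between $L$ and $R$. It is an *$(A,B)$-cut* if $A\cap R=B\cap L=\emptyset$. The minimum of $w(S)$ over all $(A,B)$-cuts is denoted $\mathrm{mincut}_H(A,B)$.

**Terminology about Flows.** An *$A$-$B$ flow* assigns nonnegative weights to $A$-$B$ paths, where a single vertex of $A\cap B$ counts as a path. The paths containing a vertex $v$, possibly as an endpoint, must have total weight at most $w(v)$. By the maxflow-mincut theorem, $\mathrm{mincut}_H(A,B)$ is the maximum value of such a flow. It is also the least weight of a set that meets every $A$-$B$ path.

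**Proposition 2.2.** *If $s\ne t$ are non-adjacent, then $\kappa(s,t)=\mathrm{mincut}_G(N(s),N(t))$. If they are adjacent and capacities are unit, then $\kappa(s,t)\le\mathrm{mincut}_G(N(s),N(t))\le2\kappa(s,t)$.*

*Proof.* Let $s,t$ be non-adjacent. An $s$-$t$ separator meets every $N(s)$-$N(t)$ path, since such a path extends to an $s$-$t$ walk. Conversely, a set $S$ meeting every $N(s)$-$N(t)$ path meets the interior of every $s$-$t$ path. So $S\setminus\{s,t\}$ is a separator.

In the adjacent case, $\kappa(s,t)=c+1$, where $c$ is the connectivity after deleting the edge $st$. The interiors of the $c$ paths, together with the path $(t,s)$, are $c+1$ disjoint $N(s)$-$N(t)$ paths. A separator of size $c$ in $G-st$, together with $s$ and $t$, meets all $N(s)$-$N(t)$ paths. ∎

**Well-linked Decomposition.** We use the following vertex-cut form of well-linkedness.

**Definition 2.3.** A set $Y\subseteq V(H)$ is *$\phi$-well-linked in $H$* if every cut $(L,S,R)$ of $H$ satisfies
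$$w(S)\ge\phi\cdot\min\{w(Y\cap L),w(Y\cap R)\}.$$

Let $\lambda=\lceil\log n\rceil$. The next lemma, proved in Section 4, splits any set into well-linked pieces and leaves a much lighter remainder.

**Lemma 2.4.** *For some $\phi=\Omega(1/\log^3n)$, an algorithm $\mathsf{Partition}(G,T)$ does the following in $m^{1+o(1)}$ time. Given $T\subseteq V$, it returns disjoint sets $K_1,K_2,\dots\subseteq V$ with no edges between them, and subsets $Y_j\subseteq T\cap K_j$. With high probability,*

- *each $Y_j$ is $\phi$-well-linked in $G[K_j]$, and*
- *the remainder $T'=(V\setminus\bigcup_jK_j)\cup(T\setminus\bigcup_jY_j)$ has $w(T')\le w(T)/\lambda$.*

**Clusters and Centers.** Put $T_1=V$, and let $T_{i+1}$ be the remainder of $\mathsf{Partition}(G,T_i)$. Then $T_{\ell+1}=\emptyset$ for some
$$\ell\le1+\log_\lambda(nW)=O(\log n/\log\log n).$$
It will be important that $2^\ell=n^{o(1)}$ although $1/\phi$ is only polylogarithmic.

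The sets $T_i$ need not be nested. The *level* of a vertex $v$ is the largest $i$ with $v\in T_i$. Consider the subgraph induced by the vertices of level at most $i$. A *level-$i$ cluster* is a connected component $C$ of this subgraph that contains a vertex of level $i$. Its *core* $X_C$ is its set of level-$i$ vertices.

The cores partition $V$, so there are at most $n$ clusters. Clusters of the same level are disjoint and non-adjacent. A cluster that meets a cluster of higher level is contained in it.

Form $G^+$ from $G$ by adding, for each cluster $C$, a *center* $z_C$ of capacity $w(V)+1$ whose neighborhood is $X_C$. Well-linkedness ensures that the centers add little connectivity.

**Lemma 2.5.** *For all $A,B\subseteq V$, we have $\mathrm{mincut}_{G^+}(A,B)\le(1+\ell/\phi)\cdot\mathrm{mincut}_G(A,B)$.*

*Proof.* A level-$i$ cluster $C$ is connected and avoids $T_{i+1}$. It therefore lies in a single set $K_j$ returned by $\mathsf{Partition}(G,T_i)$. Since $X_C\subseteq T_i\setminus T_{i+1}$, we have $X_C\subseteq Y_j$.

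Let $(L,S,R)$ be a minimum $(A,B)$-cut of $G$. For each of the $\ell$ calls and each set $Y_j$ that it returns, mark the lighter of $Y_j\cap L$ and $Y_j\cap R$. The cut restricts to a cut of $G[K_j]$, so this marked set has weight at most $w(S\cap K_j)/\phi$. The total marked weight is at most $\ell\,w(S)/\phi$.

Move all marked vertices into $S$. Every core now avoids $L$ or avoids $R$. Put $z_C$ in $R$ if $X_C$ avoids $L$, and in $L$ otherwise. This gives an $(A,B)$-cut of $G^+$. ∎

Let $C^+$ consist of $C$ and the centers of all clusters contained in $C$, including $z_C$. For $s\in V$, define
$$\rho_C(s)=\mathrm{mincut}_{G[C]}(N(s)\cap C,X_C),\qquad \rho^+_C(s)=\mathrm{mincut}_{G^+[C^+]}(N(s)\cap C,X_C).$$
Here $s$ need not belong to $C$. We can now prove the formula from the introduction.

**Lemma 2.6.** *Let $s,t\in V$ and $\mu=\mathrm{mincut}_G(N(s),N(t))$. Then*
$$\mu\le\sum_C\min\{\rho_C(s),\rho_C(t)\}\qquad\text{and}\qquad\sum_C\min\{\rho^+_C(s),\rho^+_C(t)\}\le\ell(1+\ell/\phi)\,\mu.$$

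*Proof.* Take an $N(s)$-$N(t)$ flow of value $\mu$ in $G$. A flow path whose highest level is $i$ lies in a level-$i$ cluster $C$ and meets $X_C$. Assign the path to $C$, and split it at a vertex of $X_C$. The prefixes of the paths assigned to $C$ form a flow from $N(s)\cap C$ to $X_C$ in $G[C]$. Their reversed suffixes form a flow from $N(t)\cap C$ to $X_C$. So the value assigned to $C$ is at most $\min\{\rho_C(s),\rho_C(t)\}$, which proves the first inequality.

For the second, let $(L,S,R)$ be a minimum $(N(s),N(t))$-cut of $G^+$. Since $w(S)\le w(V)$, no center lies in $S$. If $z_C\in R$, then $X_C\cap L=\emptyset$. The cut then restricts to an $(N(s)\cap C,X_C)$-cut of $G^+[C^+]$, and so $\rho_C^+(s)\le w(S\cap C)$. If $z_C\in L$, the same argument gives $\rho_C^+(t)\le w(S\cap C)$. Each vertex lies in at most $\ell$ clusters, so the sum is at most $\ell\,w(S)$. Now apply Lemma 2.5. ∎

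**The Main Lemma.** By Lemma 2.6, it suffices to find numbers between $\rho_C(s)$ and $O(\rho_C^+(s))$. Call a Boolean product *light* if its left factor has at most $2n$ rows, at most $2n$ columns and $\tilde O(m)$ ones, and its right factor has $k$ columns. Section 3 proves the following.

**Lemma 2.7.** *An algorithm $\mathsf{CoreCuts}(G^+,Q)$ returns with high probability integers $\tilde\rho_C(s)$ satisfying*
$$\rho_C(s)\le\tilde\rho_C(s)\le64\,\rho_C^+(s)$$
*for every cluster $C$ and every $s\in Q$. It uses $n^{o(1)}$ light products and $(m+nk)\cdot n^{o(1)}$ additional time.*

**Counting with Boolean Products.** We need weighted sums, but only approximately. These reduce to Boolean products by random sampling, in the manner of Cohen [Coh97]. Appendix A gives the proof.

**Lemma 2.8.** *Let $M$ be a $0/1$ matrix with at most $2n$ rows and at most $2n$ columns. Let $Z$ be a nonnegative matrix with $k$ columns, whose nonzero entries are $\mathrm{poly}(\Lambda)$-bit rationals in $[2^{-\Lambda},2^\Lambda]$. Given $\eta\in(0,1]$, one can compute with high probability a matrix that lies entrywise between $MZ$ and $(1+\eta)MZ$.*

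*This takes $\mathrm{poly}(\Lambda,1/\eta,\log n)$ Boolean products of $M$ with matrices of $k$ columns, and $nk\cdot\mathrm{poly}(\Lambda,1/\eta,\log n)$ additional time. The output entries are dyadic rationals with $O(\log(2/\eta))$ significant bits.*

**The Algorithm.** The tools combine as follows.

> **Algorithm 1:** $\mathsf{VertexAPMC}(G,Q)$
>
> 1. Build the clusters and $G^+$ by repeated calls to $\mathsf{Partition}$.
> 2. Compute $\tilde\rho\gets\mathsf{CoreCuts}(G^+,Q)$.
> 3. For $j=0,\dots,\lfloor\log(64nW)\rfloor$:
>    - For $s\in Q$ and each cluster $C$, set $M_j[s,C]=1$ if $\tilde\rho_C(s)\ge2^j$, and $0$ otherwise.
>    - Use Lemma 2.8 to find $P_j$ with $M_jM_j^{\mathsf T}\le P_j\le2M_jM_j^{\mathsf T}$ entrywise.
> 4. Return $\tilde\kappa=\sum_j2^jP_j$.

**Lemma 2.9.** *With high probability, for all $s,t\in Q$ the value $\tilde\kappa(s,t)$ lies between $\mu$ and $O(\log^5n)\cdot\mu$, where $\mu=\mathrm{mincut}_G(N(s),N(t))$.*

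*Proof.* For an integer $a\ge0$, the sum of the powers $2^j\le a$ with $j\ge0$ lies in $[a,2a]$. Hence $\tilde\kappa(s,t)\in[\Phi,4\Phi]$, where $\Phi=\sum_C\min\{\tilde\rho_C(s),\tilde\rho_C(t)\}$. Lemmas 2.6 and 2.7 give $\mu\le\Phi\le64\ell(1+\ell/\phi)\mu=O(\log^5n)\cdot\mu$. ∎

**Lemma 2.10.** *Algorithm 1 uses $n^{o(1)}$ light products and $(m+nk)\cdot n^{o(1)}$ additional time.*

*Proof.* Lemmas 2.4 and 2.7 cover the first two steps. We have $\tilde\rho_C(s)>0$ only if $s$ has a neighbor in $C$. So each $M_j$ has at most $\ell\sum_s\deg(s)=\tilde O(m)$ ones. Step 3 makes $O(\log n)$ calls to Lemma 2.8 with $\Lambda=\eta=1$, and all their products are light. ∎

*Proof of Theorem 1.1.* Take $Q=V$. A light product amounts to $O(1)$ Boolean products of $n\times n$ matrices. The theorem follows from Proposition 2.2 and Lemmas 2.9 and 2.10. ∎

*Proof of Theorem 1.3.* Subdivide each edge by a vertex that carries its capacity, and let $Q$ be the set of original vertices. These are now pairwise non-adjacent, and their vertex mincut values are the required values. The new graph has $O(m)=O(n^2)$ vertices and edges, and $k=n$. Each light product can be evaluated directly in $\tilde O(mn)$ time. Lemmas 2.9 and 2.10 give the result. ∎

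## 3 Connectivity to Well-linked Sets

This section proves Lemma 2.7. We first show that, with the help of the centers, flows to a core need only short paths. Let $h=3\cdot2^\ell=n^{o(1)}$. Write $\mathrm{flow}^h_H(A,X)$ for the maximum value of an $A$-$X$ flow in $H$ whose paths have at most $h$ vertices.

**Proposition 3.1.** *For every cluster $C$ and vertex $s$, we have $\mathrm{flow}^h_{G^+[C^+]}(N(s)\cap C,X_C)\ge\rho_C(s)$.*

*Proof.* Let $P$ be a path in $G[C]$ whose vertices have level at most $j$. We claim that $G^+[C^+]$ has a walk with the same endpoints and at most $3(2^j-1)$ vertices, using only centers and vertices of $P$.

We use induction on $j$, the case $j=0$ being vacuous. If $P$ has no level-$j$ vertex, the induction hypothesis applies. Otherwise, $P$ lies in a level-$j$ cluster $C'\subseteq C$. Its first and last level-$j$ vertices $u,v$ belong to $X_{C'}$. Replace the segment from $u$ to $v$ by $(u,z_{C'},v)$. Apply the induction hypothesis to the segments strictly before $u$ and strictly after $v$, if they are nonempty. The resulting walk has at most $2\cdot3(2^{j-1}-1)+3=3(2^j-1)$ vertices.

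Apply the claim to every path of a flow of value $\rho_C(s)$ in $G[C]$, and delete cycles. No vertex of $G$ carries more flow than before. A center carries at most $\rho_C(s)\le w(V)$. ∎

Second, short flows from many source sets can be approximated together.

**Lemma 3.2.** *Let $H$ be an induced subgraph of $G^+$, and let $X$ and $A_s$ $(s\in Q)$ be subsets of $V(H)$. With high probability, one can compute for each $s\in Q$ and each connected component $D$ of $H$ a number $\mathrm{val}(s,D)$ such that*
$$\mathrm{flow}^h_{H[D]}(A_s\cap D,X\cap D)\le\mathrm{val}(s,D)\le64\cdot\mathrm{mincut}_{H[D]}(A_s\cap D,X\cap D).$$
*This takes $n^{o(1)}$ light products and $(m+nk)\cdot n^{o(1)}$ additional time.*

**Proof of Lemma 2.7.** Fix a level. Let $H$ be the subgraph of $G^+$ induced by the union of the sets $C^+$ over the clusters of this level. These sets are exactly the components of $H$. Let $X$ be the union of the cores of these clusters, and let $A_s=N(s)\cap V(H)$. Apply Lemma 3.2 and set $\tilde\rho_C(s)=\lfloor\mathrm{val}(s,C^+)\rfloor$.

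The upper bound is immediate. The lower bound follows from Proposition 3.1, since $\rho_C(s)$ is an integer. Repeating for all $\ell$ levels proves the lemma. ∎

### 3.1 Short Flows from Many Sources: Proof of Lemma 3.2

We first describe the algorithm for one source set $A$ and one component $D$. Let $\mathcal W$ be the set of walks in $H[D]$ from $A$ to $X$ with at most $h$ vertices. Sums and products along a walk count repeated vertices with multiplicity. Let $U=w(V)+1$, which bounds all capacities, and put
$$g=1+\frac1h,\qquad\theta=\frac1{h^2(2n)^h},\qquad J=2h\left\lceil\log\frac{2U}{\theta}\right\rceil=O(h^2\log n).$$

The algorithm stores one multiplier $y_v$ per vertex. In round $r$, these define
$$x_r(P)=\theta g^r\prod_{v\in P}y_v\quad(P\in\mathcal W),\qquad F_r=\sum_{P\in\mathcal W}x_r(P).$$
Let $\mathrm{load}_r(v)$ be the sum of $x_r(P)$ over all visits of walks $P\in\mathcal W$ to $v$.

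> **Algorithm 2:** $\mathsf{ShortFlow}(H[D],A,X)$
>
> 1. Set $y_v\gets1$ for all $v\in D$.
> 2. For $r=0,\dots,J-1$:
>    - Compute $\tilde F_r\in[F_r,2F_r]$, and $e_r(v)\in[\mathrm{load}_r(v),2\,\mathrm{load}_r(v)]$ for all $v\in D$.
>    - Let $B_r=\{v\in D:e_r(v)\ge w(v)\}$.
>    - Set $y_v\gets y_v/g$ for all $v\in B_r$.
> 3. Return $16\max_r\tilde F_r$.

Let $b_r(P)\le h$ be the number of visits of $P$ to $B_r$. The update rule says that
$$x_{r+1}(P)=g^{\,1-b_r(P)}\,x_r(P).\tag{1}$$
Let $F^*=\max_{0\le r<J}F_r$.

**Proposition 3.3.** *We have $\mathrm{load}_r(v)\le2w(v)$ for all $v\in D$ and $0\le r\le J$. Consequently, $F^*\le2\,\mathrm{mincut}_{H[D]}(A\cap D,X\cap D)$.*

*Proof.* There are at most $h(2n)^h$ walks, and each visits $v$ at most $h$ times. So $\mathrm{load}_0(v)\le1$. If $v\in B_r$, then by (1) no walk through $v$ gains weight. If $v\notin B_r$, then $\mathrm{load}_{r+1}(v)\le g\cdot\mathrm{load}_r(v)<2w(v)$. The first claim follows by induction.

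Every walk in $\mathcal W$ meets the separator $S$ of a minimum cut. Hence $F_r\le\sum_{v\in S}\mathrm{load}_r(v)\le2w(S)$. ∎

**Proposition 3.4.** *We have $\mathrm{flow}^h_{H[D]}(A\cap D,X\cap D)\le16F^*$.*

*Proof.* We show that the sets $B_r$ are light on average, yet meet every short path often.

Since $g^h\ge2$, convexity gives $g^{-b}\le1-b/(2h)$ for $0\le b\le h$. Every $v\in B_r$ has $\mathrm{load}_r(v)\ge w(v)/2$. So (1) yields
$$\frac{F_{r+1}}g\le F_r-\frac1{2h}\sum_{P}b_r(P)x_r(P)=F_r-\frac1{2h}\sum_{v\in B_r}\mathrm{load}_r(v)\le F_r-\frac{w(B_r)}{4h}.$$
Sum over $r<J$, and use $1-1/g\le1/h$ and $J\ge h$:
$$\sum_{r<J}w(B_r)\le4h\Big(F_0+\frac1h\sum_{r=1}^{J-1}F_r\Big)\le8JF^*.\tag{2}$$

For every $P\in\mathcal W$, Proposition 3.3 gives $\theta g^{\,J-\sum_{r<J}b_r(P)}=x_J(P)\le2U$. Using $g^h\ge2$ again,
$$\sum_{r<J}b_r(P)\ge J-h\log(2U/\theta)\ge J/2.\tag{3}$$

Finally, let $f$ be any flow on paths in $\mathcal W$, with value $|f|$. By (3), the capacity constraints, and (2),
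$$\frac J2\,|f|\le\sum_{r<J}\sum_Pf(P)b_r(P)\le\sum_{r<J}w(B_r)\le8JF^*.\qquad∎$$

The output lies in $[16F^*,32F^*]$, so these two propositions give the bounds in Lemma 3.2. It remains to compute the estimates in Step 2.

**Lemma 3.5.** *With high probability, Algorithm 2 can be run for all sets $A_s$ and all components $D$ using $n^{o(1)}$ light products and $(m+nk)\cdot n^{o(1)}$ additional time.*

*Proof.* Let $M$ be the adjacency matrix of $H$, and let $\circ$ denote the entrywise product. Fix $s$ and a round $r$, and collect the multipliers from all components into one vector $y$. Define
$$\alpha_1=y\circ\mathbf 1_{A_s},\quad\alpha_{j+1}=y\circ(M\alpha_j),\qquad\gamma_1=y\circ\mathbf 1_X,\quad\gamma_{j+1}=y\circ(M\gamma_j).$$
Thus $\alpha_j(v)$ is the sum of $\prod_{u\in P}y_u$ over the $j$-vertex walks $P$ from $A_s$ to $v$. The value $\gamma_j(v)$ is the same sum over walks from $v$ to $X$. Splitting a walk at a visit to $v$ gives
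$$\mathrm{load}_r(v)=\frac{\theta g^r}{y_v}\sum_{\substack{i,j\ge1\\ i+j\le h+1}}\alpha_i(v)\gamma_j(v).$$
For a component $D$, we also have $F_r=\theta g^r\sum_{j\le h}\sum_{v\in X\cap D}\alpha_j(v)$.

The multipliers depend on $s$, but $M$ does not. We therefore place the vectors for all $s\in Q$ side by side. Each step of either recurrence becomes one product of $M$ with a nonnegative matrix of $k$ columns, followed by entrywise scaling.

Compute these products by Lemma 2.8, with $\eta=1/(2h)$ and fresh randomness. All terms are nonnegative, and each term in the two formulas passes through at most $h-1$ products. So the results overestimate by a factor of at most $(1+\eta)^h\le2$, as required.

Each $y_v$ is a power of $g$ in $[g^{-J},1]$. Hence all nonzero vector entries lie between $g^{-Jh}$ and $2(2n)^h$, and we may take $\Lambda=O(h^2\log n)$. All other arithmetic is exact, on rationals with $\mathrm{poly}(h,\log n)$ bits. There are at most $2hJ$ calls to Lemma 2.8, and $M$ has $O(m)$ ones. The bounds follow because $\mathrm{poly}(h,\log n)=n^{o(1)}$. ∎

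This proves Lemma 3.2.

## 4 Well-linked Partitioning with Vertex Capacities

We now prove Lemma 2.4. We use the cut-matching game [KRV09], with fake edges and pruning as in [CGL+20]. Related vertex expander decompositions appear in [LS22]. We give a proof because we need capacities, almost-linear time and polylogarithmic loss together.

In a multigraph $\Gamma$, the *volume* of a vertex set is its total degree. We say that $\Gamma$ has *conductance at least $\psi$* if every bipartition is crossed by at least $\psi$ times as many edges as the smaller volume of its two sides. In each round of the cut-matching game, a cut player bisects a fixed set of $q$ tokens. It then receives an arbitrary perfect matching between the two halves.

**Theorem 4.1** ([OSVV08]). *For even $q\le n^{O(1)}$, a randomized cut player running in $\tilde O(q)$ time ensures the following with high probability. After $r=\mathrm{polylog}(n)$ rounds, the union of the matchings has conductance at least $\psi$, where $\psi=\Theta(1/\log n)$ and $\psi\le1$.*

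To obtain this form, recall that their strategy reaches edge expansion $\Omega(\log q)$ in $O(\log^2q)$ rounds, with at least constant probability. Run it $\Theta(\log n)$ times and take the union. With high probability a constant fraction of the runs succeed, which gives conductance $\Omega(1/\log q)$.

**Theorem 4.2** (Expander pruning [SW19]). *Let $\Gamma$ have conductance at least $\psi$, and let $F$ be a set of at most $\psi|E(\Gamma)|/10$ edges. In $\tilde O(|E(\Gamma)|/\psi^2)$ time, one can find a vertex set $\Pi$ of volume at most $8|F|/\psi$ such that $\Gamma-F-\Pi$ has conductance at least $\psi/6$.*

**Theorem 4.3** ([CKL+22, BCK+23]). *An integral maximum flow in a directed network with $m$ arcs and integer capacities at most $U$ can be found deterministically in $m^{1+o(1)}\log U$ time.*

Fix the parameters
$$\beta=\lceil2\lambda\log(nW)\rceil,\qquad\epsilon=\frac{\psi}{120\lambda},\qquad\phi=\frac{\psi}{48(\beta+1)}=\Omega(1/\log^3n).$$
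The basic step either certifies most of the terminals or finds a sparse, fairly balanced cut.

**Lemma 4.4.** *Let $H$ be an induced subgraph of $G$ with $n_H$ vertices and $m_H$ edges, and let $\emptyset\ne T\subseteq V(H)$. In $(n_H+m_H)\cdot n^{o(1)}$ time, one can find with high probability either*

1. *a set $Y\subseteq T$ that is $\phi$-well-linked in $H$ and has $w(T\setminus Y)\le w(T)/(2\lambda)$, or*
2. *a cut $(L,S,R)$ of $H$ with $\min\{w(T\cap L),w(T\cap R)\}\ge\beta\,w(S)+\epsilon\,w(T)/2$.*

*Proof.* Let $\tau=\epsilon\,w(T)/(4\beta n_H)$ and $\hat w(v)=\lfloor w(v)/\tau\rfloor$. Every $Z\subseteq V(H)$ satisfies
$$w(Z)-\frac{\epsilon\,w(T)}{4\beta}\le\tau\hat w(Z)\le w(Z).\tag{4}$$
Place $2\hat w(v)$ tokens at each $v\in T$. There are $q=2\hat w(T)=\tilde O(n_H)$ tokens, and $q>0$ by (4). We run the cut player on them.

*One round.* Given a bisection, let $p(v)$ and $p'(v)$ count the tokens at $v$ in the two halves. Build a network with the following arcs:

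- from the source to $v^{\rm in}$, of capacity $p(v)$;
- from $v^{\rm in}$ to $v^{\rm out}$, of capacity $2(\beta+1)\hat w(v)$;
- from $v^{\rm out}$ to the sink, of capacity $p'(v)$;
- from $u^{\rm out}$ to $v^{\rm in}$ for each ordered pair of adjacent vertices, of capacity $q$.

Compute a maximum flow. Suppose its value is less than $(1-2\epsilon)\hat w(T)$, and let $\Sigma$ be the source side of a minimum cut. Put $L=\{v:v^{\rm out}\in\Sigma\}$ and $S=\{v\notin L:v^{\rm in}\in\Sigma\}$, and let $R$ contain the other vertices. No arc of capacity $q$ leaves $\Sigma$, so $(L,S,R)$ is a cut of $H$. Moreover,
$$2(\beta+1)\hat w(S)+p(R)+p'(L)<(1-2\epsilon)\hat w(T).$$
Since $p(V(H))=\hat w(T)$ and $p(S)\le2\hat w(S)$, this implies
$$2\hat w(T\cap L)\ge p(L)=\hat w(T)-p(R)-p(S)>2\beta\hat w(S)+2\epsilon\hat w(T).$$
Multiplying by $\tau/2$ and using (4), we get
$$w(T\cap L)\ge\beta\,w(S)-\tfrac14\epsilon\,w(T)+\tfrac34\epsilon\,w(T).$$
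The same holds for $R$, so we return this cut as outcome 2.

Otherwise, decompose the flow into paths. Only their endpoints are needed, and dynamic trees find them in near-linear time [ST83]. The paths match all but at most $\epsilon q$ tokens of each half. Complete the matching with arbitrary *fake* edges and give it to the cut player.

*Choosing $Y$.* Suppose all $r$ rounds finish. The union $\Gamma$ of the matchings is $r$-regular and, with high probability, has conductance at least $\psi$. Its set $F$ of fake edges has size at most $\epsilon qr\le\psi|E(\Gamma)|/10$. Apply Theorem 4.2 and let $\Gamma'=\Gamma-F-\Pi$.

Call a token *good* if it belongs to $\Gamma'$ and has degree at least $r/2$ there. We have $|\Pi|\le8\epsilon q/\psi$. The remaining tokens lose total degree at most $2|F|+8|F|/\psi\le10\epsilon qr/\psi$. So at most $28\epsilon q/\psi$ tokens are not good.

Let $Y$ consist of the vertices $v\in T$ that have $\hat w(v)\ge1$ and at least $\hat w(v)$ good tokens. Every $v\in T\setminus Y$ has at least $\hat w(v)$ tokens that are not good. Therefore $\hat w(T\setminus Y)\le56\epsilon\hat w(T)/\psi$, and (4) gives
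$$w(T\setminus Y)\le57\epsilon\,w(T)/\psi\le w(T)/(2\lambda).$$

*Well-linkedness.* Let $(L,S,R)$ be any cut of $H$, and let $a=\min\{\hat w(Y\cap L),\hat w(Y\cap R)\}$. Split the tokens of $\Gamma'$ into those placed in $L$ and the rest. Both sides have volume at least $ra/2$, so at least $\psi ra/12$ edges of $\Gamma'$ cross.

Each crossing edge comes from a flow path with exactly one endpoint in $L$, and this path meets $S$. Over all rounds, at most $2(\beta+1)r\,\hat w(S)$ flow paths meet $S$. Hence $\hat w(S)\ge2\phi a$. Finally, $w(S)\ge\tau\hat w(S)$, and $\tau\hat w(v)\ge w(v)/2$ for every $v\in Y$. This gives $w(S)\ge\phi\min\{w(Y\cap L),w(Y\cap R)\}$, which is outcome 1.

The running time is that of $\mathrm{polylog}(n)$ maxflow calls, plus $\tilde O(n_H+m_H)$. ∎

**Proof of Lemma 2.4.** Process induced subgraphs $H$ recursively, starting from $G$. If $H$ has no vertex of $T$, output $K=V(H)$ and $Y=\emptyset$. Otherwise, apply Lemma 4.4 to $H$ and $T\cap V(H)$. In outcome 1, output $K=V(H)$ and $Y$. In outcome 2, discard $S$ and recurse on $H[L]$ and $H[R]$. The output sets $K$ are disjoint and non-adjacent.

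Charge each discarded set $S$ to the side with less terminal weight, at rate at most $1/\beta$ per unit of terminal weight. Whenever a terminal is charged, the terminal weight of its subgraph at least halves. So the discarded weight is at most $w(T)\log(nW)/\beta\le w(T)/(2\lambda)$. The terminals omitted in outcome 1 weigh at most $w(T)/(2\lambda)$ in total. Hence $w(T')\le w(T)/\lambda$.

Each recursive call has at most a $1-\epsilon/2$ fraction of its parent's terminal weight, so the depth is $\mathrm{polylog}(n)$. Subgraphs at the same depth are disjoint. The total time is therefore $m^{1+o(1)}$. ∎

## 5 Conclusion

We showed that polylogarithmic approximation of all vertex mincut values in a capacitated undirected graph is equivalent to Boolean matrix multiplication, up to $n^{o(1)}$ factors. This does not resolve the question of [HLSW23] on using matrix multiplication for exact values. It is also open whether a constant factor can be achieved in $n^{\omega+o(1)}$ time. Our analysis loses logarithmic factors both in adding the centers and in summing over levels.

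A second question concerns unit capacities. There our bound is nearly optimal if $\omega=2$, but the reduction in Proposition 1.2 needs large capacities. An unconditional $n^{2+o(1)}$-time approximation may therefore exist. The main obstacle in our approach is estimating the connectivities $\rho_C(s)$ without matrix multiplication.

## Appendix A: Reductions to and from Boolean Matrix Multiplication

**Proof of Lemma 2.8.** One Boolean product identifies the zero entries of $MZ$. Every other entry lies in $[2^{-\Lambda},2n2^\Lambda]$.

For each power of two $\sigma\in[2^{-\Lambda},4n2^\Lambda]$, sample a Boolean matrix $Z'$ whose entries are independently $1$ with probability $1-e^{-Z[u,s]/\sigma}$. If $a=(MZ)[v,s]$, then entry $(v,s)$ of the Boolean product of $M$ and $Z'$ is zero with probability $e^{-a/\sigma}$.

Repeat $O(\eta^{-2}\log(n\Lambda))$ times, and let $\hat p_\sigma$ be the observed frequency of zero in this entry. By Hoeffding's inequality, with high probability
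$$|\hat p_\sigma-e^{-a/\sigma}|\le\eta/100$$
for all entries and all $\sigma$. It suffices to evaluate the sampling probabilities to additive error $\eta/(400n)$, since this changes the probability of zero by at most $\eta/200$.

For a nonzero entry $a$, choose any $\sigma$ with $\hat p_\sigma\in[0.3,0.7]$. One exists, because some $\sigma$ has $a/\sigma\in(1/2,1]$. For the chosen $\sigma$ we have $e^{-a/\sigma}\in[0.29,0.71]$, so $a/\sigma\ge0.34$ and
$$\big|\sigma\ln(1/\hat p_\sigma)-a\big|\le\frac{\sigma\eta}{29}\le\frac{\eta a}9.$$
Thus $(1+\eta/3)\,\sigma\ln(1/\hat p_\sigma)$ lies in $[a,(1+\eta/2)a]$. Rounding up to $O(\log(2/\eta))$ significant bits keeps it in $[a,(1+\eta)a]$. ∎

**Proof of Proposition 1.2.** Given Boolean matrices $M$ and $M'$, create vertices $s_i$ and $t_j$ of capacity $1$, and vertices $x_l$ of capacity $2n\lceil\alpha\rceil$, for $1\le i,j,l\le n$. Join $s_i$ to $x_l$ if $M[i,l]=1$, and join $x_l$ to $t_j$ if $M'[l,j]=1$. To make the graph connected, add a vertex of capacity $1$ adjacent to all others.

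If entry $(i,j)$ of the product is $1$, then $s_i$ and $t_j$ have a common neighbor $x_l$, and so $\kappa(s_i,t_j)\ge2n\alpha$. Otherwise, deleting all other vertices of capacity $1$ separates them, and so $\kappa(s_i,t_j)\le2n-1$. An $\alpha$-approximation distinguishes the two cases. ∎
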